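\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem*{notn}{Notation}

\renewcommand{\labelenumi}{\textup{(\roman{enumi})}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\ptp}{\mathbin{\widehat{\otimes}}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\abs}[1]{\lvert #1\rvert}
\newcommand{\eps}{\varepsilon}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\Env}{\mathsf{E}_p}
\newcommand{\F}{\mathsf{F}}
\newcommand{\WAP}{\operatorname{WAP}}
\newcommand{\emp}{\varnothing}

\title{\sc Amenable Banach algebras of type $p$, and the threshold at $p=2$}
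\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
An amenable Banach algebra which is isomorphic to a Hilbert space is known to be finite-dimensional. We determine how far this extends in the scale of type: there is an infinite-dimensional amenable Banach algebra of type $p$ if and only if $p<2$.

In one direction, a homomorphism from an amenable Banach algebra has finite rank whenever it factors linearly through a space of type~$2$. No reflexivity or approximation property is assumed. In the other direction, for each $1<p<2$ we construct a simple, infinite-dimensional, amenable Banach algebra which is a quotient of $\ell^p$, hence uniformly convex, and which has the metric approximation property. Applied to a triangular Banach algebra, the construction answers a question of Runde on the approximation property for quotients of amenable algebras.

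\medskip\noindent
MSC 2020: 46H20 (primary); 46B07, 46B28, 46H25 (secondary).
\end{abstract}

\tableofcontents

\section{Introduction}

Amenability, in the sense of B.~E.~Johnson \cite{J-mem}, is a condition on the multiplication of a Banach algebra, but it also restricts the underlying Banach space. The familiar infinite-dimensional examples, such as group algebras and nuclear $\mathrm{C}^*$-algebras, contain copies of $\ell^1$ or $c_0$. It is an old problem to decide how close such an algebra can come to Hilbert space. The subject began with a conjecture of J.~E.~Gal\'e, T.~J.~Ransford and M.~C.~White \cite{GRW}, that reflexivity alone forces finite dimension. The main published results may be collected as follows.

\begin{thm}[Gal\'e--Ransford--White; Johnson; Ghahramani--Loy--Willis; Runde]\label{t:known}
A reflexive, amenable Banach algebra $A$ is finite-dimensional in each of the following cases:
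\begin{enumerate}
\item every primitive ideal has finite codimension \cite{GRW};
\item every maximal left ideal is complemented \cite{J-wc}, as happens when $A$ is isomorphic to a Hilbert space \cite{GLW};
\item $A$ has the approximation property and every operator $A\to A^*$ is compact, as happens when $A$ is isomorphic to $\ell^q$ with $2<q<\infty$ \cite{R98}.
\end{enumerate}
\end{thm}

Part (ii) was refined in \cite{Zhang}. V.~Runde \cite{R01} sought Banach space properties that could replace complementation, and considered $\mathcal{L}^q$-spaces under the extra hypothesis that all quotients by maximal left ideals have the approximation property. Later contributions include \cite[\S6]{GT} and \cite{Oktay}. These papers leave open the case of $L^q[0,1]$ for $q\neq2$. They also leave open whether uniform convexity is enough, with or without the approximation property.

We show that the dividing line is type~$2$.

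\begin{thm}\label{t:type2}
Let $A$ be a $K$-amenable Banach algebra and $\theta:A\to B$ a homomorphism of Banach algebras. Suppose $\theta=RS$, where $S:A\to E$ and $R:E\to B$ are bounded linear maps and $E$ has type $2$ with constant $T$. Then $\theta(A)$ is finite-dimensional and semisimple, and
\[ \log_4\dim\theta(A)\leq 1+4\pi K^2T^6\norm{R}^4\norm{S}^4 . \]
In particular, every amenable Banach algebra of type $2$ is finite-dimensional.
\end{thm}

This covers all subspaces of quotients of $L^q$-spaces and of Schatten classes $S^q$, for $2\leq q<\infty$. It also covers non-reflexive spaces of type $2$, which exist by \cite{James}. The next theorem shows that no smaller exponent will do.

\begin{thm}\label{t:example}
Let $1<p<2$. Let $Z\neq0$ be a commutative unital Banach algebra which is isomorphic, as a Banach space, to a quotient of $\ell^p$. There is an infinite-dimensional unital Banach algebra $\Env(Z)$ such that:
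\begin{enumerate}
\item $\Env(Z)$ is linearly isometric to a quotient of $\ell^p$, and so is uniformly convex and of type $p$;
\item $\Env(Z)$ is amenable;
\item if $Z$ has the approximation property, then $\Env(Z)$ has the metric approximation property;
\item the centre of $\Env(Z)$ is isomorphic to $Z$, and $\Env(\C)$ is simple.
\end{enumerate}
\end{thm}

Thus the conjecture of \cite{GRW} is true for spaces of type $2$, but fails below that exponent even in the presence of both uniform convexity and the metric approximation property. In particular the compactness assumption in Theorem~\ref{t:known}(iii) cannot be dropped. Runde also asked, at the end of \cite{R01}, whether the approximation property passes from an amenable algebra to its quotients by closed left ideals. Corollary~\ref{c:runde} shows that it does not, even for uniformly convex algebras.

The construction has parallels with work of Y.~Choi, E.~Samei and R.~Stokke \cite{CSS} on the enveloping dual Banach algebra $\F(A)$. They pass from an algebra to an envelope with better compactness properties, and reduce amenability questions for the envelope to derivations $x\mapsto x\cdot u-u\cdot x$, where the product map sends $u$ to $1$. They then produce modules by applying the envelope to triangular algebras, an idea that they trace to F.~Gourdeau. We use a different envelope, whose norm is designed to make a sequence of such derivations tend to zero, and in Section~\ref{s:triangular} we apply it to triangular algebras as they do.

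The estimates have several sources. Our identity \eqref{eq:commutator} is an algebra-valued version of the device by which P.~Enflo \cite{Enflo} and A.~M.~Davie \cite{Davie} make two normalized traces close in projective norm. The underlying relations, and the proof of simplicity, follow J.~Cuntz \cite{Cuntz}; for $\ell^1$-algebras built on such relations see \cite{DLR,DH}. The use of a weight to turn $\ell^p$ into a convolution algebra goes back to J.~Wermer \cite{Wermer}. In Theorem~\ref{t:type2}, we represent tensors by Gaussian vectors, as in the theorems of S.~Kwapie\'n \cite{Kwapien} and B.~Maurey \cite{Maurey}.

The paper is arranged as follows. Section~\ref{s:prelim} fixes terminology and proves two lemmas on matrices. Theorem~\ref{t:type2} is proved in Section~\ref{s:type2}. We construct $\Env(Z)$ in Section~\ref{s:envelope} and prove its amenability in Section~\ref{s:amenable}. Section~\ref{s:AP} completes the proof of Theorem~\ref{t:example}. Triangular algebras are treated in Section~\ref{s:triangular}, and Section~\ref{s:closing} records what remains open.

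\section{Preliminaries}\label{s:prelim}

\subsection{Terminology}

Scalars are complex, and homomorphisms between Banach algebras are continuous. Algebra norms are submultiplicative, but an identity element need not have norm $1$.

Let $\Delta:A\ptp A\to A$ be the product map. We call $A$ \emph{$K$-amenable} if there is a net $(u_\alpha)$ in $A\ptp A$ with $\norm{u_\alpha}\leq K$ such that
\[ x\cdot u_\alpha-u_\alpha\cdot x\to0,\qquad \Delta(u_\alpha)x\to x\qquad(x\in A). \]
By \cite{J-diag}, $A$ is amenable if and only if it is $K$-amenable for some $K$, and if and only if it has a virtual diagonal. By density we may take each $u_\alpha$ to be a finite sum $\sum a_i\otimes b_i$ with $\sum\norm{a_i}^2\leq K$ and $\sum\norm{b_i}^2\leq K$.

If $X$ is a contractive Banach $A$-bimodule, the \emph{triangular algebra} $A\ltimes X$ is the space $A\oplus_1X$ with product $(a,x)(b,y)=(ab,a\cdot y+x\cdot b)$.

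We use a theorem of I.~Kaplansky \cite{Kap}: if $B$ is a Banach algebra and $z\in zBz$ for every $z\in B$, then $B$ is finite-dimensional. Such an algebra is also semisimple, since each non-zero right ideal contains a non-zero idempotent.

The approximation property passes to isomorphic spaces, to complemented subspaces and to $\ell^p$-sums. A separable reflexive space which has it has the metric approximation property \cite[\S1.e]{LT}.

\subsection{Gaussian averages}

Let $g_1,g_2,\dots$ be independent standard complex Gaussian variables. For a tuple $x=(x_1,\dots,x_n)$ in a Banach space, written as a row or as a column, put
\[ \gamma(x)=\Bigl(\Ex\Bigl\Vert\sum_i g_ix_i\Bigr\Vert^2\Bigr)^{1/2}. \]
The space has \emph{type $p$ with constant $T$} if $\gamma(x)\leq T(\sum\norm{x_i}^p)^{1/p}$ for all tuples $x$. Up to the value of the constant, this agrees with the definition by random signs.

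Scalar matrices act on rows from the right and on columns from the left. For such a matrix, $\norm{D}$ denotes the Euclidean operator norm. For a row $a$ and a column $b$ of equal length in a Banach algebra, write $a\odot b=\sum a_i\otimes b_i$ and $ab=\sum a_ib_i$. Then
\begin{equation}\label{eq:gauss}
\gamma(aD)\leq\norm{D}\gamma(a),\qquad \gamma(Db)\leq\norm{D}\gamma(b),\qquad \norm{ab}\leq\gamma(a)\gamma(b).
\end{equation}
The first two inequalities are the ideal property of Gaussian averages \cite[Chapter 12]{DJT}. The third holds because $ab=\Ex\,(\sum g_ia_i)(\sum\overline{g_i}b_i)$. By the triangle inequality, $\gamma$ is subadditive under concatenation of tuples.

\subsection{Flat matrices}

Let $1<p<2$ and let $p'$ be the conjugate exponent. Write $\norm{M}_{p\to p'}$ for the norm of a finite scalar matrix as a map from $\ell^p$ to $\ell^{p'}$. Call $M$ \emph{$\eps$-flat} if $\norm{M}\leq1$ and all its entries have modulus at most $\eps$.

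\begin{lem}\label{l:ppprime}
\begin{enumerate}
\item If $M$ is $\eps$-flat, then $\norm{M}_{p\to p'}\leq\eps^{2/p-1}$.
\item If $X$ is isometric to a quotient of $\ell^p$, then for every finite matrix $M$ and all $x_j\in X$,
\[ \Bigl(\sum_i\Bigl\Vert\sum_jM(i,j)x_j\Bigr\Vert^{p'}\Bigr)^{1/p'}\leq\norm{M}_{p\to p'}\Bigl(\sum_j\norm{x_j}^p\Bigr)^{1/p}. \]
\end{enumerate}
\end{lem}

\begin{proof}
Part (i) is Riesz--Thorin interpolation between $\ell^1\to\ell^\infty$ and $\ell^2\to\ell^2$. In (ii), by lifting the $x_j$ we may suppose $X=\ell^p$. Since $p\leq p'$, Minkowski's inequality bounds the left side by
\[ \Bigl(\sum_n\Bigl(\sum_i\Bigl|\sum_jM(i,j)x_j(n)\Bigr|^{p'}\Bigr)^{p/p'}\Bigr)^{1/p}. \]
Now apply the scalar inequality for each $n$.
\end{proof}

\begin{lem}\label{l:flat}
Given $m\in\N$ and $0<\eps<1$, there are $N\in\N$ and $2N\times N$ matrices $P_a,Q_a$ $(1\leq a\leq m)$ such that each block matrix $(P_a\ \ Q_a)$ is unitary, and the following are all $\eps$-flat:
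\[ P_a,\quad Q_a,\quad P_aP_a^*-Q_aQ_a^*,\quad P_aQ_b^*\quad(\text{all }a,b);\qquad P_aP_b^*,\quad Q_aQ_b^*\quad(a\neq b). \]
\end{lem}

\begin{proof}
Put $n=2N$. Choose the $m$ unitary matrices independently according to Haar measure, and call their rows $\rho_{a,h}$. Each entry to be estimated is either a coordinate of a row, or has the form $\rho_{a,h}D\rho_{b,h'}^*$ for one of five fixed contractions $D$.

If $\rho$ is uniform on the unit sphere of $\C^d$ and $\norm{v}\leq1$, then $\abs{\langle v,\rho\rangle}>\eps$ with probability at most $(1-\eps^2)^{d-1}$. When $(a,h)\neq(b,h')$, the row $\rho_{b,h'}$, conditioned on $\rho_{a,h}$, is uniform on the sphere of a subspace of dimension at least $n-1$. So the probability that one of these entries, or one of the coordinates, exceeds $\eps$ in modulus is $O(m^2n^2(1-\eps^2)^{n-2})$.

There remain the diagonal entries of $P_aP_a^*-Q_aQ_a^*$ and $P_aQ_a^*$. For these it suffices that $\abs{\rho_{a,h}(\Sigma\otimes I_N)\rho_{a,h}^*}\leq\eps$ for each of the three Pauli matrices $\Sigma$. Each such variable is distributed as $2\beta-1$, where $\beta$ has the $\operatorname{Beta}(N,N)$ law, so its fourth moment is $3/((n+1)(n+3))$. The probability of a failure here is therefore at most $9m/(\eps^4n)$. Both bounds tend to $0$ as $N\to\infty$.
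\end{proof}

\section{Homomorphisms that factor through a space of type $2$}\label{s:type2}

Throughout this section we assume the hypotheses of Theorem~\ref{t:type2}. Replacing $E$ and $B$ by closed subspaces, we may suppose that $S$ and $\theta$ have dense range. Put
\[ \Gamma=\norm{R}\norm{S}\,T\sqrt{K}. \]

The strategy is to find, for each $z\in B$, elements of $B$ which imitate spectral projections. If $z$ has many widely separated scales, the differences of these elements span a large copy of $\ell^\infty_n$, and type~$2$ rules this out. The projections come from linear algebra.

\begin{lem}[Cutting a tensor identity]\label{l:cut}
Let $v\in B^n$, $r\in B^N$ be rows and $b\in B^n$, $k\in B^N$ columns, with $v\odot b=r\odot k$. There is an increasing family $(\Pi_t)_{t>0}$ of orthogonal projections on $\C^N$, and there are scalar matrices $X_t,Y_t$, such that
\[ r\Pi_t=vX_t,\quad\norm{X_t}\leq t,\qquad (I-\Pi_t)k=Y_tb,\quad\norm{Y_t}\leq1/t. \]
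\end{lem}

\begin{proof}
Let $G=\{(f(b),f(k)):f\in B^*\}\subseteq\C^n\oplus\C^N$, where $f$ is applied entrywise. Applying $\mathrm{id}\otimes f$ to the hypothesis shows that $v\xi=r\eta$ for all $(\xi,\eta)\in G$.

Let $H\subseteq\C^N$ be the image of $G$ under the second coordinate map. For $\eta\in H$, let $X\eta$ be the vector $\xi$ of least norm with $(\xi,\eta)\in G$. Then $X:H\to\C^n$ is linear. Let $\Pi_t$ be the orthogonal projection onto the subspace of $H$ spanned by the eigenvectors of $(X^*X)^{1/2}$ with eigenvalue at most $t$. The matrix $X_t=X\Pi_t$ has the required properties.

For $(\xi,\eta)\in G$ we have $\norm{(I-\Pi_t)\eta}\leq\norm{X\eta}/t\leq\norm{\xi}/t$. Hence $\xi\mapsto(I-\Pi_t)\eta$ is a well-defined linear map on a subspace of $\C^n$, and it extends to a matrix $Y_t$ of norm at most $1/t$. Then $(I-\Pi_t)f(k)=Y_tf(b)$ for all $f\in B^*$, which gives the second identity.
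\end{proof}

\begin{lem}\label{l:spectral}
Let $z\in B$ and $\delta>0$. There are $N\in\N$, a linear map $y:M_N(\C)\to B$, and an increasing family $(\Pi_t)_{t>0}$ of orthogonal projections in $M_N(\C)$, such that:
\begin{enumerate}
\item $y(\Pi_t)=zx_t$ for some $x_t\in B$ with $\norm{x_t}\leq\Gamma^2t$;
\item $\norm{z-y(\Pi_t)z}\leq\delta+(\Gamma+\delta)(\Gamma/t+\delta)$;
\item $\gamma(y(D_1),\dots,y(D_m))\leq(\Gamma+\delta)\Gamma T\sqrt m$ for all contractions $D_1,\dots,D_m\in M_N(\C)$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\delta'>0$ be small. Choose $x\in A$ with $\norm{z-\theta(x)}<\delta'$. Then choose a finite sum $u=\sum a_i\otimes b_i$ with $\sum\norm{a_i}^2\leq K$, $\sum\norm{b_i}^2\leq K$, $\norm{x\cdot u-u\cdot x}<\delta'$ and $\norm{\Delta(u)x-x}<\delta'$. Let $a$ be the row $(\theta a_i)$, and let $b$ and $b'$ be the columns $(\theta b_i)$ and $(Sb_i)$. Since $E$ has type $2$,
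\[ \gamma(a)\leq\Gamma,\qquad\gamma(b)\leq\norm{R}\gamma(b')\leq\Gamma. \]
We have
\[ za\odot b-a\odot bz=(z-\theta x)a\odot b-a\odot b(z-\theta x)+(\theta\otimes\theta)(x\cdot u-u\cdot x). \]
Each term on the right can be written as $c\odot d$ with $\gamma(c)\gamma(d)=O(\delta')$; for the last term this again uses type~$2$. Rescale each pair so that both factors are $O(\sqrt{\delta'})$, and concatenate. If $\delta'$ is small enough, we obtain a row $c$ and a column $d$ with
\[ za\odot b=a\odot bz+c\odot d,\qquad\gamma(c)\leq\delta,\quad\gamma(d)\leq\delta,\quad\norm{abz-z}\leq\delta. \]

Put
\[ r=(a\ \ c),\qquad\tilde b=\binom{b}{0},\qquad\tilde d=\binom{0}{d},\qquad k=\tilde bz+\tilde d. \]
Then $za\odot b=r\odot k$ and $\gamma(r)\leq\Gamma+\delta$. Apply Lemma~\ref{l:cut} with $v=za$, and define $y(D)=rD\tilde b$. We find that $y(\Pi_t)=z\,(aX_t\tilde b)$, and that
\[ abz-y(\Pi_t)z=r(I-\Pi_t)(k-\tilde d)=rY_tb-r(I-\Pi_t)\tilde d. \]
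Parts (i) and (ii) now follow from \eqref{eq:gauss}.

For (iii), extend $b'$ by zeros to a column $\tilde b'\in E^N$, so that $\norm{y(D)}\leq(\Gamma+\delta)\norm{R}\gamma(D\tilde b')$. By Fubini's theorem, the type $2$ inequality in $E$, and \eqref{eq:gauss},
\[ \Ex\,\gamma\Bigl(\sum_lg_lD_l\tilde b'\Bigr)^2\leq T^2\sum_l\gamma(D_l\tilde b')^2\leq T^2m\,\gamma(b')^2. \]
Combining the last two estimates gives (iii).
\end{proof}

For $f\in B^*$ and $z\in B$, write $f\cdot z$ for the functional $x\mapsto f(zx)$.

\begin{dfn}
We say that $B$ \emph{has $n$ scales} if, for each $\eps>0$, there exist $z,w_1,\dots,w_n\in B$, $f_1,\dots,f_n\in B^*$ and $0<t_0<\dots<t_n$ such that, for $1\leq j\leq n$,
\[ \norm{f_j}\leq2,\quad\norm{zw_j}\leq1,\quad f_j(zw_j)=1,\quad\norm{f_j\cdot z}\leq\eps/t_{j-1},\quad\norm{w_j}\leq\eps t_j. \]
\end{dfn}

Clearly an algebra with $n$ scales has any smaller number of scales.

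\begin{prop}\label{p:scales}
If $B$ has $2^m$ scales, then $m\leq4\pi\Gamma^4T^2$.
\end{prop}

\begin{proof}
Put $n=2^m$, let $0<\eps<1$, and take data as in the definition. Apply Lemma~\ref{l:spectral} to $z$ with $\delta=\min(\eps,1/t_n)$. Implied constants below depend only on $\Gamma$ and $m$.

Define $\psi_j\in B^*$ by $\psi_j(x)=f_j(xzw_j)$, so that $\norm{\psi_j}\leq2$. For $i<j$, part (i) of the lemma gives
\[ \abs{\psi_j(y(\Pi_{t_i}))}\leq\norm{f_j\cdot z}\,\Gamma^2t_i\leq\Gamma^2\eps. \]
For $i\geq j$, part (ii) gives
\[ \abs{1-\psi_j(y(\Pi_{t_i}))}\leq2\norm{z-y(\Pi_{t_i})z}\,\norm{w_j}=O(\eps). \]
Hence $\psi_j(y(\Pi_{t_i}-\Pi_{t_{i-1}}))=\delta_{ij}+O(\eps)$ for $1\leq i,j\leq n$.

List the elements of $\{-1,1\}^m$ as $\chi_1,\dots,\chi_n$, and put
\[ D_l=\sum_{i=1}^n\chi_i(l)(\Pi_{t_i}-\Pi_{t_{i-1}})\qquad(1\leq l\leq m). \]
These are contractions, and $\psi_j(y(D_l))=\chi_j(l)+O(\eps)$. Given values of $g_1,\dots,g_m$, choose $j$ so that $\chi_j(l)\operatorname{Re}g_l\geq0$ for all $l$. Applying $\psi_j$, we get
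\[ 2\Bigl\Vert\sum_lg_l\,y(D_l)\Bigr\Vert\geq\sum_l\abs{\operatorname{Re}g_l}-O(\eps)\sum_l\abs{g_l}. \]
Since $\Ex\abs{\operatorname{Re}g_l}=\pi^{-1/2}$, part (iii) of the lemma yields
\[ m\pi^{-1/2}-O(\eps)\leq2(\Gamma+\eps)\Gamma T\sqrt m. \]
Let $\eps\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:type2}]
Let $z\in B$. We first show that $zB$ is closed. If not, then $x\mapsto zx$ does not map $B$ onto $Y=\overline{zB}$, so the adjoint map $Y^*\to B^*$ is not bounded below. Fix $\eps>0$ and put $t_0=1$. Given $t_{j-1}$, choose $f_j\in Y^*$ of norm $2$ with $\norm{f_j\cdot z}\leq\eps/t_{j-1}$, and extend it to $B$ with the same norm. As $zB$ is dense in $Y$, there is $w_j$ with $\norm{zw_j}\leq1$ and $f_j(zw_j)=1$. Take $t_j>\max(t_{j-1},\norm{w_j}/\eps)$ and continue. Thus $B$ has $n$ scales for every $n$, contradicting Proposition~\ref{p:scales}.

By Lemma~\ref{l:spectral}(i) and (ii), there are elements $h\in zB$ with $\norm{z-hz}$ arbitrarily small. In particular $z\in zB$. By the open mapping theorem there is $C$ such that each $v\in zB$ equals $zw$ for some $w$ with $\norm{w}\leq C\norm{v}$. So we may choose $h$ with $\norm{v-hv}\leq\frac12\norm{v}$ for all $v\in zB$. Left multiplication by $h$ is then a bijection of $zB$. Choose $e\in zB$ with $he=h$. Since $h(ez-z)=0$, we have $z=ez\in zBz$. By Kaplansky's theorem, $B$ is finite-dimensional and semisimple.

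It remains to bound the dimension when $B\neq0$. As $B$ is a direct sum of matrix algebras, it contains non-zero orthogonal idempotents $e_1,\dots,e_n$ with $\dim B\leq n^2$. Put $B_0=0$ and $B_j=(e_1+\dots+e_j)B$. These subspaces strictly increase. So there are $v_j\in B_j$ and $f_j\in B_{j-1}^\perp$ with $\norm{v_j}\leq1$, $\norm{f_j}\leq2$ and $f_j(v_j)=1$. For $0<\rho<1$ put
\[ z=\sum_i\rho^ie_i,\qquad w_j=\sum_{i\leq j}\rho^{-i}e_iv_j,\qquad t_j=\rho^{-j-1/2}. \]
Then $zw_j=v_j$, while $t_{j-1}\norm{f_j\cdot z}$ and $\norm{w_j}/t_j$ are $O(\rho^{1/2})$ as $\rho\to0$. Hence $B$ has $n$ scales. Proposition~\ref{p:scales} gives $\log_2n\leq1+4\pi\Gamma^4T^2$, which implies the stated bound.
\end{proof}

We record two consequences. The second requires only the weaker kind of diagonal introduced in \cite{CSS}.

\begin{cor}
A homomorphism $\theta:A\to B$ of Banach algebras has finite rank in each of the following cases:
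\begin{enumerate}
\item $A$ is amenable, and $\theta$ is absolutely $q$-summing for some $q<\infty$;
\item $\F(A)$ is Connes-amenable, and $B$ is reflexive and of type $2$.
\end{enumerate}
\end{cor}

\begin{proof}
In (i) we may suppose $q\geq2$. By Pietsch's factorization theorem \cite[Chapter 2]{DJT}, $\theta$ factors through a closed subspace of an $L^q$-space, and this has type $2$.

In (ii) we may suppose that $\theta$ has dense range. For an $A$-bimodule $X$, let $\WAP(X^*)$ consist of those functionals whose left and right orbit maps $A\to X^*$ are weakly compact. By \cite[\S6]{CSS}, Connes-amenability of $\F(A)$ is equivalent to the existence of $\mathbf m\in\WAP((A\ptp A)^*)^*$ with
\[ a\cdot\mathbf m=\mathbf m\cdot a,\qquad\langle\mathbf m,\Delta^*(a\cdot f)\rangle=f(a)\qquad(a\in A,\ f\in\WAP(A^*)). \]
The orbit maps of any functional in the range of $\theta^*$ or $(\theta\otimes\theta)^*$ factor through $B$, so they are weakly compact. Hence $\mathbf m\circ(\theta\otimes\theta)^*$ is a well-defined element of $(B\ptp B)^{**}$. It satisfies the identities of a virtual diagonal on $\theta(A)$, and so on $B$ by continuity. Thus $B$ is amenable, and Theorem~\ref{t:type2} applies to its identity map.
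\end{proof}

\section{Creating an $\ell^p$-envelope}\label{s:envelope}

From now on, $p$ and $Z$ are as in Theorem~\ref{t:example}. Give $Z$ a quotient norm from $\ell^p$, multiplied by a constant large enough to make it submultiplicative. Then $Z$ is still isometric to a quotient of $\ell^p$. Put
\[ \nu=\norm{1_Z}\geq1,\qquad\kappa=(128\nu)^{-1/2}, \]
and fix a sequence $(z_n)$ in the unit ball of $Z$ with dense linear span.

Let $L$ be the unital $Z$-algebra with generators $s_i,t_i$ $(i\in\N)$ and relations
\[ t_is_j=\delta_{ij}1. \]
It is a free $Z$-module whose basis consists of the \emph{monomials} $s_{i_1}\cdots s_{i_a}t_{j_1}\cdots t_{j_b}$, with $a,b\geq0$. Let $\varphi:L\to Z$ take the coefficient of the monomial $1$. Note that $\varphi$ vanishes on each $s_iL$ and on each $Lt_i$.

We shall enlarge the generating set of $L$, put a weighted $\ell^p$-norm on formal words in the enlarged set, and give $L$ the quotient norm.

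\subsection{Letters and words}

We will choose disjoint finite sets $\Omega_1,\Omega_2,\dots$. To each $\omega\in\Omega_k$ correspond two formal \emph{letters} $\sigma_\omega$ and $\tau_\omega$, said to have \emph{level}~$k$. The \emph{degree} of a word is the sum of the levels of its letters, and its length is written $\abs{v}$. A word is \emph{normal} if all its $\sigma$-letters precede all its $\tau$-letters. The empty word is $\emp$.

Let $\cV$ be the free $Z$-module on the normal words, with norm
\begin{equation}\label{eq:norm}
\Bigl\Vert\sum_v\xi(v)v\Bigr\Vert=\Bigl(\sum_v(1+\abs{v})^{2p}\norm{\xi(v)}^p\Bigr)^{1/p}.
\end{equation}
Its completion is isometric to a quotient of $\ell^p$. The degree of $\xi\in\cV$ is the largest degree of a word occurring in it, with $\deg0=0$. Each letter will be given a value in $L$. Multiplying values gives a $Z$-linear map $\cV\to L$, which we write as $\xi\mapsto[\xi]$.

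The letters are chosen recursively, together with a partition of $\N$ into consecutive finite intervals $I_1,I_2,\dots$. We will have $I_k\subseteq\Omega_k$. The letters indexed by $I_k$ are called \emph{plain}, and the others \emph{special}.

Suppose that the levels below $k$ have been dealt with. Let $x_1,\dots,x_m\in\cV$ list $z_1\emp,\dots,z_k\emp$ and all the plain letters of level less than $k$. We call these the \emph{test elements} for stage $k$, and assign level $0$ to each $z_n\emp$. Choose $0<\eps<1$ with
\begin{equation}\label{eq:eps}
36\,\nu(m+1)^2k^2\eps^{2/p-1}\leq\tfrac1{128}.
\end{equation}
Let $N=N_k$ and $P_a,Q_a$ be given by Lemma~\ref{l:flat}. Let $I_k$ consist of the next $N$ integers, and use it to index the columns of $P_a$ and $Q_a$. Put
\[ \Omega_k=I_k\sqcup\{(a,h):1\leq a\leq m,\ 1\leq h\leq2N\}, \]
where pairs arising at different stages are regarded as distinct. The values of the new letters are
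\begin{equation}\label{eq:values}
\begin{aligned}
{}[\tau_i]&=\kappa t_i, &\qquad [\tau_{a,h}]&=k\sum_{i\in I_k}\bigl(P_a(h,i)[x_a]+Q_a(h,i)\bigr)t_i,\\
[\sigma_i]&=\kappa s_i, & [\sigma_{a,h}]&=k\sum_{i\in I_k}s_i\bigl(\overline{P_a(h,i)}-\overline{Q_a(h,i)}\,[x_a]\bigr).
\end{aligned}
\end{equation}
This completes the recursion. The plain letters ensure that $\cV\to L$ is surjective.

\begin{lem}[Cancellation rule]\label{l:rule}
If $\omega$ and $\omega'$ have different levels, then $[\tau_\omega][\sigma_{\omega'}]=0$. For each $k$ there are finitely many scalar matrices $M_{k,r}$ on $\Omega_k\times\Omega_k$, and elements $y_{k,r}\in\cV$ of degree less than $2k$, such that
\[ [\tau_\omega][\sigma_{\omega'}]=\sum_rM_{k,r}(\omega,\omega')[y_{k,r}]\quad(\omega,\omega'\in\Omega_k),\qquad\sum_r\norm{M_{k,r}}_{p\to p'}\norm{y_{k,r}}\leq\tfrac1{64}. \]
\end{lem}

\begin{proof}
The first assertion holds because the sets $I_k$ are disjoint.

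Fix $k$. Let $x_{ab}$ be the concatenation $x_ax_b$, except that $x_{ab}=\kappa^2\delta_{ij}\emp$ when $x_a=\tau_i$ and $x_b=\sigma_j$. Then $x_{ab}\in\cV$ and $[x_{ab}]=[x_a][x_b]$. The elements $\emp$, $x_a$, $x_{ab}$ have degree less than $2k$ and norm at most $9\nu$.

Split $\Omega_k$ into the block $I_k$, numbered $0$, and the blocks numbered $a=1,\dots,m$. By \eqref{eq:values}, the matrix $([\tau_\omega][\sigma_{\omega'}])$ has the following blocks:
\begin{equation}\label{eq:blocks}
\begin{aligned}
(0,0):&\quad\kappa^2I,\\
(a,0):&\quad\kappa k\bigl(P_a[x_a]+Q_a\bigr),\\
(0,b):&\quad\kappa k\bigl(P_b^*-Q_b^*[x_b]\bigr),\\
(a,b):&\quad k^2\bigl(P_aP_b^*[x_a]-Q_aQ_b^*[x_b]-P_aQ_b^*[x_{ab}]+Q_aP_b^*\bigr).
\end{aligned}
\end{equation}
When $a=b$, combine the first two terms of the last line into $k^2(P_aP_a^*-Q_aQ_a^*)[x_a]$. Take the pairs $(M_{k,r},y_{k,r})$ to be the individual terms so obtained, with each matrix extended by zeros.

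The $(0,0)$ block contributes $\kappa^2\nu=1/128$ to the sum. There are at most $4(m+1)^2$ other terms. In each of them the matrix is an $\eps$-flat matrix multiplied by a scalar of modulus at most $k^2$. By Lemma~\ref{l:ppprime}(i) and \eqref{eq:eps}, together they contribute at most $1/128$.
\end{proof}

\subsection{The product estimate}

We lift the product of $L$ to a $Z$-bilinear operation $*$ on $\cV$. We do not need this operation to be associative.

Let $v,v'$ be normal words. If $vv'$ is normal, put $v*v'=vv'$. Otherwise $v=v_1\tau_\omega$ and $v'=\sigma_{\omega'}v_2$. Put $v*v'=0$ if $\omega$ and $\omega'$ have different levels, and
\[ v*v'=\sum_rM_{k,r}(\omega,\omega')\,(v_1*y_{k,r})*v_2 \]
if both have level $k$. Since $\deg y_{k,r}<2k$, induction on $\deg v+\deg v'$ shows simultaneously that this is well defined and that
\[ \deg(\xi*\eta)\leq\deg\xi+\deg\eta,\qquad[\xi*\eta]=[\xi][\eta]\qquad(\xi,\eta\in\cV). \]

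\begin{prop}\label{p:product}
For all $\xi,\eta\in\cV$ we have $\norm{\xi*\eta}\leq32\norm{\xi}\norm{\eta}$.
\end{prop}

\begin{proof}
First consider concatenation, using formula \eqref{eq:norm} for arbitrary words. For each $n$,
\[ \sum_{a+b=n}\frac{(1+n)^2}{(1+a)^2(1+b)^2}\leq\sum_{a+b=n}\Bigl(\frac1{1+a}+\frac1{1+b}\Bigr)^2\leq\frac{2\pi^2}3<8. \]
Consequently
\[ (1+\abs v)^2\norm{(\xi\eta)(v)}\leq8\max_{v=v_1v_2}(1+\abs{v_1})^2\norm{\xi(v_1)}\,(1+\abs{v_2})^2\norm{\eta(v_2)}. \]
Taking $p$th powers and summing over $v$ gives $\norm{\xi\eta}\leq8\norm\xi\norm\eta$.

We now use induction on $\deg\xi+\deg\eta$. Write
\[ \xi=\xi_0+\sum_\omega\xi_\omega\tau_\omega,\qquad\eta=\eta_0+\sum_\omega\sigma_\omega\eta_\omega, \]
where $\xi_0$ involves no $\tau$-letters and $\eta_0$ involves no $\sigma$-letters. Put
\[ \alpha_k=\Bigl(\sum_{\omega\in\Omega_k}\norm{\xi_\omega}^p\Bigr)^{1/p},\qquad\beta_k=\Bigl(\sum_{\omega\in\Omega_k}\norm{\eta_\omega}^p\Bigr)^{1/p}. \]
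The weight increases with length, so $\sum\alpha_k^p\leq\norm\xi^p$ and $\sum\beta_k^p\leq\norm\eta^p$. As $p\leq2$, it follows that $\sum\alpha_k\beta_k\leq\norm\xi\norm\eta$.

For $\omega\in\Omega_k$ let $\zeta_{r,\omega}=\sum_{\omega'\in\Omega_k}M_{k,r}(\omega,\omega')\eta_{\omega'}$. By the definition of $*$,
\[ \xi*\eta=\xi_0\eta+(\xi-\xi_0)\eta_0+\sum_k\sum_r\sum_{\omega\in\Omega_k}(\xi_\omega*y_{k,r})*\zeta_{r,\omega}. \]
The first two terms are concatenations. In each non-zero term of the triple sum,
\[ \deg\xi_\omega+\deg y_{k,r}+\deg\zeta_{r,\omega}<\deg\xi+\deg\eta, \]
so the inductive hypothesis applies to both products. By H\"older's inequality and Lemma~\ref{l:ppprime}(ii),
\[ \sum_{\omega\in\Omega_k}\norm{\xi_\omega}\norm{\zeta_{r,\omega}}\leq\norm{M_{k,r}}_{p\to p'}\,\alpha_k\beta_k. \]
Lemma~\ref{l:rule} now gives
\[ \norm{\xi*\eta}\leq16\norm\xi\norm\eta+\frac{32^2}{64}\sum_k\alpha_k\beta_k\leq32\norm\xi\norm\eta.\qedhere \]
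\end{proof}

\begin{dfn}
For $y\in L$ put $\abs{y}_\infty=\inf\{\norm\xi:\xi\in\cV,\ [\xi]=y\}$. By Proposition~\ref{p:product}, the seminorm $32\abs{\cdot}_\infty$ is submultiplicative. The \emph{$\ell^p$-envelope} $\Env(Z)$ is the Hausdorff completion of $L$ for this seminorm. The notation suppresses the choices made above.
\end{dfn}

\begin{prop}\label{p:nonzero}
The Banach algebra $\Env(Z)$ is infinite-dimensional and is linearly isometric to a quotient of $\ell^p$. The map $z\mapsto z1$ embeds $Z$ isomorphically in $\Env(Z)$, and $\varphi$ induces a bounded projection onto this copy of $Z$.
\end{prop}

\begin{proof}
Up to the factor $32$, the space $\Env(Z)$ is the quotient of the completion of $\cV$ by the closure of $\{\xi:[\xi]=0\}$. So it is isometric to a quotient of $\ell^p$.

A non-empty normal word begins with a $\sigma$-letter or ends with a $\tau$-letter. By \eqref{eq:values}, its value lies in $\sum s_iL$ or in $\sum Lt_i$, and so is annihilated by $\varphi$. Therefore $\varphi([\xi])=\xi(\emp)$, and $\norm{\varphi(y)}\leq\abs y_\infty$ for all $y\in L$. This proves the assertions about $Z$. In particular $1\neq0$ in $\Env(Z)$, so the relations $t_is_j=\delta_{ij}1$ show that the $s_i$ remain linearly independent there.
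\end{proof}

\section{Amenability of $\Env(Z)$}\label{s:amenable}

The factor $k$ in \eqref{eq:values} did no harm in the previous section, because flatness absorbed it. We now use it to make derivations small.

\begin{thm}\label{t:amenable}
The Banach algebra $A=\Env(Z)$ is amenable.
\end{thm}

\begin{proof}
Each letter has norm $4\nu$ in $\cV$, so its value has norm at most $C=128\nu$ in $A$. Put
\[ u_k=\frac1{N_k}\sum_{i\in I_k}t_i\otimes s_i\in A\ptp A. \]
Then $\Delta(u_k)=1$ and $\norm{u_k}\leq C^2/\kappa^2$. Let $d_k:A\to A\ptp A$ be the derivation $d_k(y)=y\cdot u_k-u_k\cdot y$. We must show that $d_k(y)\to0$ for each $y\in A$.

Let $x_a$ be a test element for stage $k$. Since $P_a^*P_a=Q_a^*Q_a=I$ and $P_a^*Q_a=0$, formula \eqref{eq:values} gives
\begin{equation}\label{eq:commutator}
\sum_{h=1}^{2N_k}[\tau_{a,h}]\otimes[\sigma_{a,h}]=k^2\sum_{i\in I_k}\bigl([x_a]t_i\otimes s_i-t_i\otimes s_i[x_a]\bigr)=k^2N_k\,d_k([x_a]).
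\end{equation}
Hence $\norm{d_k([x_a])}\leq2C^2/k^2$. Each of $z_n1$, $\kappa s_i$ and $\kappa t_i$ is the value of a test element at all sufficiently late stages. So $d_k\to0$ at each of these elements, and they generate $A$ as a Banach algebra.

The derivations $d_k$ are uniformly bounded, so $y\mapsto(y,(d_k(y))_k)$ is a continuous homomorphism from $A$ to the triangular algebra $A\ltimes\ell^\infty(A\ptp A)$. It sends the generators into the closed subalgebra $A\ltimes c_0(A\ptp A)$, and therefore sends all of $A$ there.
\end{proof}

This proves parts (i) and (ii) of Theorem~\ref{t:example}.

\section{The approximation property, and the centre of $\Env(Z)$}\label{s:AP}

A quotient of $\ell^p$ need not have the approximation property. We show that $\Env(Z)$ is assembled from copies of $Z$ by repeatedly taking $\ell^p$-sums and passing to equivalent norms. No control on the constants of equivalence is required.

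\begin{notn}
For $j\geq0$, let $\cW_j$ be the set of normal words in which every letter of level greater than $j$ is plain. For $y\in L$ put
\[ \abs y_j=\inf\{\norm\xi:[\xi]=y,\ \xi\text{ is supported on }\cW_j\}. \]
Thus $\abs\cdot_0$ is a weighted $\ell^p$-norm of the coefficients of the monomials.

We say that $s_i$ and $t_i$ have level $l$ when $i\in I_l$. Let $j\geq1$, and let $\mathbf n=(n_l)_{l\geq j}$ be a finitely supported sequence of non-negative integers. Let $L(\mathbf n,j)$ be the $Z$-span of the monomials having exactly $n_l$ generators of level $l$, for every $l\geq j$. Let $\cW(\mathbf n,j)$ be the set of words in $\cW_j$ having exactly $n_l$ letters of level $l$, for every $l\geq j$.
\end{notn}

\begin{lem}\label{l:sums}
\begin{enumerate}
\item If $v\in\cW(\mathbf n,j)$, then $[v]\in L(\mathbf n,j)$.
\item For fixed $j\geq1$, the space $(L,\abs\cdot_j)$ is the algebraic $\ell^p$-sum of the subspaces $L(\mathbf n,j)$. On $L(\mathbf n,j)$, the infimum defining $\abs\cdot_j$ may be taken over elements supported on $\cW(\mathbf n,j)$.
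\item The space $(L,\abs\cdot_\infty)$ is the algebraic $\ell^p$-sum of $Z1$ and the subspaces $L((n,0,0,\dots),j)$ with $n,j\geq1$. On the latter, $\abs\cdot_\infty=\abs\cdot_j$.
\end{enumerate}
\end{lem}

\begin{proof}
Expand $[v]$ using \eqref{eq:values}. A letter of level $l\geq j$ contributes one generator of level $l$, which is an $s$ for a $\sigma$-letter and a $t$ for a $\tau$-letter. All other generators that appear have level less than $j$. So in each resulting product, every $s$ of level at least $j$ precedes every $t$ of level at least $j$. Reducing the product to a monomial either gives zero, or successively deletes pairs $t_is_i$, and these must have level less than $j$. This proves (i).

The sets $\cW(\mathbf n,j)$ partition $\cW_j$, while $L$ is the direct sum of the spaces $L(\mathbf n,j)$. By (i), the evaluation map respects these decompositions, and (ii) follows. For (iii), partition the non-empty normal words according to their highest level $j$ and the number $n$ of letters of that level. The parts are the sets $\cW((n,0,0,\dots),j)$, and the same argument applies.
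\end{proof}

\begin{lem}\label{l:local}
Let $x$ be a test element of level $i$, and $v$ a normal word. Every word occurring in $v*x$ is obtained from $v$ by deleting at most $i$ letters from the right-hand end, and then appending at most one plain letter. All letters deleted or appended have level at most $i$. The same holds for $x*v$ at the left-hand end.
\end{lem}

\begin{proof}
Use induction on $i$. The claim is clear if $i=0$ or if $vx$ is normal. Otherwise $v=v_1\tau_\omega$, and $x$ is a plain $\sigma$-letter. Then $v*x=0$ unless $\omega$ has level $i$. In that case, the first two lines of \eqref{eq:blocks} show that $v*x$ is a linear combination of $v_1$ and $v_1*x'$, for a test element $x'$ of level less than $i$. The inductive hypothesis applies to $v_1*x'$. For $x*v$, use the first and third lines of \eqref{eq:blocks}.
\end{proof}

\begin{lem}[Removing the special letters of one level]\label{l:equiv}
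For $j\geq1$, the seminorms $\abs\cdot_j$ and $\abs\cdot_{j-1}$ are equivalent on each $L(\mathbf n,j)$.
\end{lem}

\begin{proof}
Clearly $\abs\cdot_j\leq\abs\cdot_{j-1}$. For the converse, we define a $Z$-linear map $G$ on the span of $\cW(\mathbf n,j)$ in $\cV$. If $v$ has no special letter of level $j$, put $Gv=v$. Otherwise, locate the first such letter. According as $v=v_1\tau_{a,h}v_2$ or $v=v_1\sigma_{a,h}v_2$, put
\[ Gv=\frac j\kappa\sum_{i\in I_j}\bigl(P_a(h,i)\,v_1*x_a+Q_a(h,i)\,v_1\bigr)\tau_iv_2 \]
or
\[ Gv=\frac j\kappa\sum_{i\in I_j}v_1\sigma_i\bigl(\overline{P_a(h,i)}\,v_2-\overline{Q_a(h,i)}\,x_a*v_2\bigr). \]
In the first case $v_2$ contains only $\tau$-letters, and in the second $v_1$ contains only $\sigma$-letters. So all words occurring here are normal, and $[Gv]=[v]$ by \eqref{eq:values}. By Lemma~\ref{l:local}, these words lie in $\cW(\mathbf n,j)$ and have one fewer special letter of level $j$ than $v$.

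We claim that $G$ is bounded. Suppose that $v'\neq v$ occurs in $Gv$. By Lemma~\ref{l:local}, $v'$ arises from $v$ by replacing a subword of length at most $j$ with one of length at most $2$. Both subwords use only letters of level at most $j$, and each contains exactly one letter of level $j$. There are finitely many letters of level at most $j$, and both $v$ and $v'$ contain exactly $n_j$ letters of level $j$. Hence the number of non-zero entries in each row and each column of the $Z$-valued matrix of $G$ is uniformly bounded.

The lengths of $v$ and $v'$ differ by at most $j$, so the ratio of their weights is bounded. The entries of the matrix are bounded too. Indeed, $\norm{v_1*x_a}\leq32\norm{v_1}\norm{x_a}$, and every word in $v_1*x_a$ has length at least $\abs{v_1}-j$; the same reasoning applies to $x_a*v_2$. The claim follows from Schur's test.

Finally, $G^{n_j}$ is bounded, preserves values in $L$, and has range supported on $\cW_{j-1}$. By Lemma~\ref{l:sums}(ii), $\abs y_{j-1}\leq\norm{G}^{n_j}\abs y_j$ for all $y\in L(\mathbf n,j)$.
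\end{proof}

For a monomial $\mu$, let $c_\mu:L\to Z$ be the corresponding coefficient map.

\begin{prop}\label{p:AP}
The seminorm $\abs\cdot_\infty$ is a norm. The maps $c_\mu$ extend continuously to $\Env(Z)$ and separate its points. If $Z$ has the approximation property, then $\Env(Z)$ has the metric approximation property.
\end{prop}

\begin{proof}
Consider a subspace of $L$ that is the $Z$-span of a set of monomials, equipped with a seminorm. Call it \emph{good} if the following hold: the coefficient maps are continuous; their extensions separate the points of the completion; and the completion has the approximation property if $Z$ does. Goodness is preserved by equivalent seminorms, and by $\ell^p$-sums of such subspaces with disjoint sets of monomials.

We show by induction on $j$ that each $(L(\mathbf n,j),\abs\cdot_j)$ is good. By Lemma~\ref{l:equiv}, we may use $\abs\cdot_{j-1}$ instead. When $j=1$, the space is then a finite direct sum of copies of $Z$. When $j\geq2$, Lemma~\ref{l:sums}(ii) shows that it is the $\ell^p$-sum of the spaces $L((n,\mathbf n),j-1)$, $n\geq0$, and these are good by hypothesis.

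By Lemma~\ref{l:sums}(iii), $(L,\abs\cdot_\infty)$ is good. Since $\Env(Z)$ is separable and reflexive, the approximation property implies the metric approximation property.
\end{proof}

\begin{proof}[Completion of the proof of Theorem~\ref{t:example}]
Only (iv) remains. Choose $i(k)\in I_k$ for each $k$. If $\mu\neq1$ is a monomial, then $t_{i(k)}\mu s_{i(k)}=0$ for all large $k$. Since the generators are uniformly bounded in $\Env(Z)$, it follows by density that
\begin{equation}\label{eq:compress}
t_{i(k)}\,y\,s_{i(k)}\to\varphi(y)1\qquad(y\in\Env(Z)).
\end{equation}
If $y$ is central, the left side equals $y$. So the centre is $Z1$.

Now let $Z=\C$ and $0\neq y\in\Env(\C)$. By Proposition~\ref{p:AP} there is a monomial $\mu=s_{i_1}\cdots s_{i_a}t_{j_1}\cdots t_{j_b}$ with $c_\mu(y)\neq0$; choose one of least length. Put $l=t_{i_a}\cdots t_{i_1}$ and $r=s_{j_b}\cdots s_{j_1}$, so that $l\mu r=1$.

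For any monomial $\mu'$, we have $\varphi(l\mu'r)=0$ unless the $s$-part of $\mu'$ is an initial segment of that of $\mu$, and the $t$-part of $\mu'$ is a final segment of that of $\mu$. So the functional $\varphi(l\,\cdot\,r)$ is the sum of $c_\mu$ and a finite combination of coefficient maps of shorter monomials. Hence $\varphi(lyr)=c_\mu(y)\neq0$. By \eqref{eq:compress}, $t_{i(k)}lyrs_{i(k)}$ is invertible for large $k$. Thus $y$ lies in no proper ideal.
\end{proof}

\section{The envelope of a triangular algebra}\label{s:triangular}

Our envelope takes an algebra as its input. As in \cite[\S4]{CSS}, we can apply it to a module by first placing the module in the corner of a triangular algebra.

Let $X$ be a quotient of $\ell^p$, regarded as a bimodule over $\C$. Then $Z=\C\ltimes X$ satisfies the hypotheses of Theorem~\ref{t:example}. For a closed subspace $Y\subseteq X$, let $J_Y$ be the closed ideal of $\Env(Z)$ generated by $Y$.

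\begin{prop}\label{p:corner}
We have $J_Y^2=0$ and $J_Y\cap Z=Y$. The space $X/Y$ is isomorphic to a complemented subspace of $\Env(Z)/J_Y$.
\end{prop}

\begin{proof}
The subspace $Y$ is a square-zero ideal of $Z$, and $Z$ is central. So $J_Y$ is the closed span of the elements $y\mu$, with $y\in Y$ and $\mu$ a monomial. It follows that $J_Y^2=0$ and $\varphi(J_Y)=Y$, whence $J_Y\cap Z=Y$. The inclusion of $Z$ and the projection $\varphi$ induce bounded maps
\[ Z/Y\longrightarrow\Env(Z)/J_Y\longrightarrow Z/Y \]
whose composite is the identity. Finally, $Z/Y\cong\C\oplus X/Y$.
\end{proof}

\begin{cor}\label{c:runde}
There is a uniformly convex, amenable Banach algebra $A$ with the metric approximation property, and a closed two-sided ideal $J$ with $J^2=0$, such that $A/J$ fails the approximation property.
\end{cor}

\begin{proof}
Since $p'>2$, the space $\ell^{p'}$ has a closed subspace without the approximation property \cite[Theorem 2.d.6]{LT}. The dual of this subspace also fails the approximation property \cite[\S1.e]{LT}, and has the form $\ell^p/Y$. Take $A=\Env(\C\ltimes\ell^p)$ and $J=J_Y$, and apply Theorem~\ref{t:example} and Proposition~\ref{p:corner}.
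\end{proof}

\begin{rem}
It is shown in \cite{CSS} that $\F$ carries triangular algebras to triangular algebras. Our envelope preserves the square-zero ideal but loses the splitting. Indeed, a complemented closed ideal in an amenable algebra has a bounded approximate identity \cite{CL}, so $J_X$ is uncomplemented whenever $X\neq0$. Note also that the semisimplicity in Theorem~\ref{t:type2} fails at every exponent below $2$.
\end{rem}

\section{Closing remarks and questions}\label{s:closing}

Theorems~\ref{t:type2} and~\ref{t:example} show that, for $1<q<\infty$, some infinite-dimensional quotient of $\ell^q$ carries an amenable multiplication precisely when $q<2$. They do not decide whether $\ell^p$ or $L^p[0,1]$ itself carries one when $1<p<2$. Passing to a quotient is essential to our proof, since \eqref{eq:commutator} depends on linear relations among the values of the words.

We also do not know whether a single infinite-dimensional amenable algebra can have type $p$ for every $p<2$. The exponent is fixed throughout our construction, and the gain in Lemma~\ref{l:ppprime}(i) disappears as $p\to2$.

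Finally, the pointwise algebra $\ell^\infty_n$ is $1$-amenable and has type $2$ constant $O(\sqrt{\log n})$. So the bound on the dimension in Theorem~\ref{t:type2} must grow at least exponentially in $T^2$. It would be interesting to find the correct power of $T$ in the exponent.

\end{document}
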